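\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{defi}{Definition}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lemm}[defi]{Lemma}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\g{\mathfrak{g}}
\def\kk{\mathfrak{k}}
\def\U{\operatorname{U}}
\def\Sym{\operatorname{S}}
\def\gr{\operatorname{gr}}
\def\tr{\operatorname{tr}}
\def\N{\mathcal{N}}
\def\OO{\mathcal{O}}
\def\F{\mathcal{F}}
\def\RR{\mathcal{R}}
\def\pf{\noindent{\it Proof.} }
\def\qed{\hfill$\square$\vskip .2cm}

\begin{document}
\begin{center}
{\Large\bf Obstructions to Gelfand--Tsetlin formulas}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent We prove that the enveloping algebra of an exceptional simple Lie algebra has no Gelfand--Tsetlin subalgebra. We also prove that Hermitian invariants whose eigenvalues are rational, or algebraic of bounded degree, cannot resolve the multiplicities in tensor products for a simple Lie algebra of rank at least two other than $G_2$. The same holds for the restrictions from $\mathfrak{sl}_3$ to $\mathfrak{so}_3$ and from $\mathfrak{sp}_{2n}$ to $\mathfrak{sp}_{2n-2}\oplus\mathfrak{sp}_2$, $n\geq3$.
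\end{abstract}

\section{Introduction}
The theory of reduction algebras aims at an explicit description of the restriction of representations to a reductive subalgebra. Its model is the construction of Gelfand and Tsetlin \cite{GT} for $\mathfrak{gl}_n$ and $\mathfrak{so}_n$. There the basis vectors are labelled by commuting elements of the enveloping algebra. The eigenvalues are polynomials in the entries of a pattern, and the generators act by shifting these entries.

The ring of $\mathbf h$-deformed differential operators, which governs tensor products with symmetric powers, fits this model. Herlemont and Ogievetsky \cite{HO} express its natural commuting elements through the Cartan variables and the center, and so turn its generators into shift operators. One would like similar formulas for all simple Lie algebras, and for general tensor products, which are governed by the diagonal reduction algebra \cite{KO}. We show that such formulas do not exist, in two precise senses.

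The two series of Gelfand and Tsetlin are essentially the only multiplicity free restrictions \cite{Kr}. This rules out labels made of Casimir operators, but leaves an infinite-dimensional algebra of other candidates. Our results concern all of them.

Our first result, Theorem \ref{exc}, is that for $\g$ of type $G_2$, $F_4$, $E_6$, $E_7$ or $E_8$ the algebra $\U(\g)$ has no Gelfand--Tsetlin subalgebra. The definition we use involves no chain of subalgebras. It covers every commutative Harish-Chandra subalgebra, in the sense of \cite{DFO}, of maximal transcendence degree.

Our second result, Theorem \ref{labels}, concerns the missing label problem. For the restrictions named in the abstract, and several others, we find multiplicity spaces of unbounded dimension with the following property. Any Hermitian invariant whose eigenvalues are algebraic numbers of bounded degree acts on each of them as a scalar. Thus no complete set of Hermitian labels has eigenvalues given by fixed algebraic functions of integers, defined over $\Q$.

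For $\mathfrak{sl}_3\supset\mathfrak{so}_3$, the assertion that the labels cannot be made rational is usually traced to Racah \cite{Ra}. The labelling operators of lowest degree were studied in \cite{JMPW}, and those for tensor products of $\mathfrak{sl}_3$ in \cite{CPV}, where a symmetry of type $E_6$ was found. We know of no earlier proof that covers invariants of all degrees and eigenvalues of any bounded degree. Complete sets of labels for tensor products do exist, by the theory of Gaudin algebras \cite{MTV}; the obstruction lies in their eigenvalues.

Both results come from Kleinian singularities. Section \ref{time} contains two lemmas on Hamiltonian flows on Kleinian surfaces. In Section \ref{secexc} we treat the exceptional Lie algebras. In Section \ref{four} we identify the phase spaces of four basic restriction problems. In Section \ref{eig} we show that eigenvalues of bounded degree force the classical action to be algebraic. Section \ref{seclab} completes the proof of the second result, and Section \ref{com} gives corollaries and the cases left open.

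\vskip .5cm\noindent{\bf\large Notation}

\vskip .3cm\noindent
The ground field is $\C$. We put $b(\g):=(\dim\g+\operatorname{rk}\g)/2$.

A {\it pair} $\g\supset\kk$ consists of the complexified Lie algebras of compact connected groups $G\supset K$. An element of $\U(\g)$ is {\it Hermitian} if it is fixed by the antilinear anti-involution equal to $-1$ on the Lie algebra of $G$. The irreducible representations of $G$ and $K$ are $V_\lambda$ and $W_\mu$. The algebra $\U(\g)^K$ acts on the {\it multiplicity spaces} $(V_\lambda\otimes W_\mu^*)^K$.

The letter $\Pi$ denotes a finite subgroup of $\mathrm{SL}_2$, acting on $\C[p,q]$. It has {\it type $E$} if it is binary tetrahedral, octahedral or icosahedral. A nonzero binary form of degree $n>0$ is {\it stable} if all its linear factors have multiplicity less than $n/2$. In type $E$ every orbit of $\Pi$ on $\mathbb{P}^1$ has at least four points, so all nonconstant invariant forms are stable.

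\section{Time forms on Kleinian surfaces}\label{time}
By a {\it Kleinian surface} we mean an affine Poisson surface $S$ with a filtration of $\C[S]$ such that $\gr\C[S]=\C[p,q]^\Pi$. The bracket is required to lower degrees by $2$ and to induce a nonzero multiple of the Jacobian bracket. The plane is an example. Such a surface is a deformation of $\C^2/\Pi$, so it has only du Val singularities.

Let $h\in\C[S]$ be nonconstant. On a general curve $\{h=E\}$ we define the {\it time form} $\tau$ as the $1$-form taking the value $1$ on the vector field $\{h,\cdot\}$.

\begin{lemm}\label{holo}{\rm If the leading form of $h$ is stable then, for general $E$, the form $\tau$ is holomorphic on the smooth completion of $\{h=E\}$.}\end{lemm}

\pf The Rees algebra of the filtration defines a threefold with a $\C^*$-action and a function $s$ of weight one. Its fibers over $s=1$ and $s=0$ are $S$ and $\C^2/\Pi$. It is smooth along the latter fiber, away from the origin.

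Take a transversal to the $\C^*$-orbit at such a smooth point. After a linear change of $p,q$ the point is the image of $(1,0)$. We choose the transversal and its coordinates $(s,u)$ so that $s=0$ is the line $p=1$, $q=u$. Moving points along the orbits to $s=1$ maps the part $s\neq0$ of the transversal to $S$ by a local isomorphism. Finitely many such charts cover a neighborhood of infinity in $S$.

A function $f$ of degree $n$ with leading form $F$ becomes $s^{-n}\tilde f(s,u)$, where $\tilde f$ is holomorphic and $\tilde f(0,u)=F(1,u)$. Apply this to two functions whose leading forms have nonzero Jacobian at $(1,0)$, and to their bracket. We find that $\{s,u\}$ is $s^3$ times a unit. In particular the bracket does not vanish near infinity. Hence it vanishes on no curve in $S$, and $\tau$ is regular at the finite points of a general level curve.

Let $n=\deg h$ and regard $E$ as a transcendental parameter. A branch at infinity through the center of a chart is a Puiseux series $u(s)$ of positive order, with coefficients algebraic over $\C(E)$, such that $\tilde h(s,u)=Es^n$. Up to a unit,
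\begin{equation}\label{tau}
\tau=\frac{s^{n-3}\,ds}{\partial\tilde h/\partial u}=s^{-2}\,\frac{\partial u}{\partial E}\,\frac{ds}{s}\ .
\end{equation}
By Weierstrass preparation, $\tilde h$ is a unit times $\prod_{j=1}^m(u-u_j(s))$, where the $u_j$ do not depend on $E$. Stability gives $m<n/2$. On the branch we have $\sum_j\operatorname{ord}_s(u-u_j)=n$, so $\operatorname{ord}_s(u-u_j)>2$ for some $j$. Therefore $\operatorname{ord}_s\partial u/\partial E>2$, and (\ref{tau}) has no pole. \qed

A {\it real phase space} in $S$ is a compact two-dimensional symplectic orbifold $\Sigma$, embedded in $S$ as a semialgebraic set, with the following properties. Its nonempty open subsets are Zariski dense in $S$, regular functions restrict to smooth functions, and restriction preserves brackets.

Let $h\in\C[S]$ be nonconstant and real on $\Sigma$. Outside finitely many values of $E$, the level $\{h=E\}\cap\Sigma$ is a union of smooth ovals. In each family of ovals the period $P(E)=\oint\tau$ of the flow is a positive analytic function. A primitive of $P(E)/2\pi$ is called an {\it action}.

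\begin{lemm}\label{action}{\rm If $\Pi$ has type $E$, then for at least one family of ovals the action is not an algebraic function of $E$.}\end{lemm}

\pf Suppose that all actions are algebraic. Choose a smooth projective surface $\bar S$ which contains a resolution of $S$ and on which $h$ is a morphism to $\mathbb{P}^1$. Let $B\subset\C$ be a cofinite set over which the fibers $C_E$ are smooth and $\tau$ is holomorphic; it exists by Lemma \ref{holo}.

The local system $\mathbb V=H_1(C_E,\C)$ on $B$ is semisimple \cite{De}. Let $\mathbb V'\subset\mathbb V$ consist of the classes $\delta$ for which the germ $\int_\delta\tau$ has an algebraic primitive. It is a local subsystem, hence a direct summand. These primitives form a local system with finite monodromy, in which the constants have an invariant complement. So we can choose a primitive $I(\delta)$ of $\int_\delta\tau$ which is linear in $\delta\in\mathbb V'$ and compatible with analytic continuation.

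Let $c_1<\dots<c_l$ include the real points outside $B$ and the exceptional values of $h$ on $\Sigma$. For $c_i<E<c_{i+1}$ let $\delta_i$ be the class of the boundary of $\{h\leq E\}\cap\Sigma$, and put $\delta_0=\delta_l=0$. By our assumption $\delta_i\in\mathbb V'$. The derivative of the area of $\{h\leq E\}\cap\Sigma$ is the sum of the periods. So, for a suitable orientation,
\begin{equation}\label{area}
\operatorname{area}\Sigma=\sum_{i=1}^{l-1}\bigl(I(\delta_i)(c_{i+1}-0)-I(\delta_i)(c_i+0)\bigr)\ ,
\end{equation}
and all these limits are finite.

Take a small disc around $c_i$ and transport $\delta_{i-1}$ through its upper half. In the preimage of the disc in $S$, the cycle $\delta_i-\delta_{i-1}$ bounds the band $\{|h-c_i|\leq\varepsilon\}\cap\Sigma$. Links of du Val singularities have finite first homology, so this cycle also bounds, over $\Q$, in the preimage of the disc in $\bar S$.

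By the local invariant cycle theorem \cite{Cl}, such a class lies in $(\sigma-1)\mathbb V$, where $\sigma$ is the monodromy around $c_i$. Since $\mathbb V'$ is a direct summand, it lies in $(\sigma-1)\mathbb V'$. Thus
$$I(\delta_i)-I(\delta_{i-1})=\sigma\psi-\psi$$
for an algebraic function $\psi$. The Puiseux series of the right side at $c_i$ has no constant term. Hence $I(\delta_i)$ and $I(\delta_{i-1})$ have the same limit at $c_i$. The sum (\ref{area}) therefore telescopes to zero, which is impossible. \qed

\section{Exceptional Lie algebras}\label{secexc}
\begin{defi}{\rm A commutative subalgebra $\Gamma\subset\U(\g)$ is a {\it Gelfand--Tsetlin subalgebra} if its transcendence degree is at least $b(\g)$ and, for every $a\in\U(\g)$, the left $\Gamma$-module $\Gamma a\Gamma$ has finite rank.}\end{defi}

For example, suppose that $\U(\g)$ is realized faithfully by difference operators with rational coefficients in $b(\g)$ variables, the entries of a pattern. Suppose also that $b(\g)$ algebraically independent functions of these variables lie in $\U(\g)$. Then the functions lying in $\U(\g)$ form a Gelfand--Tsetlin subalgebra, since each $a$ involves only finitely many shifts.

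We need the classical analogue. A Poisson commutative subalgebra $C$ of a Poisson domain {\it acts finitely} if every element of the domain lies in a $C$-submodule $N$ of finite rank with $\{C,N\}\subset N$. We shall use the following remark three times. If the associated graded ring of a filtration is a domain, then the rank of $\gr N$ over $\gr C$ is at most the rank of $N$ over $C$. Indeed, the leading part of a nontrivial linear relation is a nontrivial linear relation.

\begin{prop}\label{cone}{\rm Let $\N$ be the nilpotent cone of an exceptional simple Lie algebra. A Poisson commutative subalgebra $C\subset\C[\N]$ of transcendence degree at least $\frac12\dim\N$ does not act finitely.}\end{prop}

\pf Let $\OO\subset\N$ be the subregular orbit; it has codimension two. By the theorem of Brieskorn and Slodowy \cite{Sl} and the splitting theorem \cite{We}, near each $e\in\OO$ the cone is an analytic Poisson product $\OO\times\C^2/\Pi$. The bracket on $\C^2$ is a unit times the Jacobian bracket.

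For $F_4$, $E_6$, $E_7$ and $E_8$ the group $\Pi$ has type $E$. For $G_2$ it is the quaternion group. Its orbits on $\mathbb{P}^1$ have four points, except for three orbits of two points, the zeros of quadratic forms $Q_1,Q_2,Q_3$. These correspond to the three outer curves of the minimal resolution, which the centralizer of $e$ permutes transitively \cite{Sl}. So they define a connected three-sheeted covering of $\OO$.

For $f\in\C[\N]$ let $v(f)$ be the order of $f$ in $(p,q)$ at a general point of $\OO$. It is twice the order of $f$ along the divisor of the Springer resolution swept out by the central exceptional curves. So $v$ is a valuation, and the conditions $v\geq j$ define coherent ideal sheaves. Their successive quotients restrict on $\OO$ to vector bundles with fibers $\C[p,q]^\Pi_j$.

Write $f_e$ for the value at $e$ of the leading term of $f$. Since $\N$ is affine, every invariant form occurs as $f_e$. The bracket along $\OO$ does not decrease orders. Hence the associated graded ring carries a bracket of degree $-2$, which on each fiber is a nonzero multiple of the Jacobian bracket.

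The restriction of $C$ to the symplectic variety $\OO$ has transcendence degree at most $\frac12\dim\N-1$. So $C$ contains $f\neq0$ with $v(f)>0$. Choose $g\in\C[\N]$ with $\{f_e,g_e\}\neq0$ for general $e$, and put $\partial:=\{f_e,\cdot\}$. Suppose that $C$ acts finitely. By the remark on ranks, for all $e$ in a dense Zariski open subset of $\OO$ there is a relation
$$\sum_j a_j\,\partial^jg_e=0\ ,$$
where the $a_j$ are binary forms, not all zero, which commute with $f_e$.

A nonzero form commuting with $f_e$ is proportional to a rational power of $f_e$. It is therefore a nonzero constant on each component of a general level curve of $f_e$. On such a component the functions $\partial^jg_e$ are linearly dependent over $\C$.

The function $g_e$ is nonconstant on this curve, so it has a pole on its completion. If $f_e$ were stable, $\partial$ would be dual to a holomorphic form, by Lemma \ref{holo} for the plane. Each application of $\partial$ would then increase the order of the pole, contradicting linear dependence. Thus $f_e$ is not stable.

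In type $E$ this is impossible. For $G_2$ it means that $f_e$ is proportional to a power of exactly one of the $Q_i$. We obtain a section of the three-sheeted covering over a dense Zariski open subset of $\OO$. This is also impossible, because the covering remains connected over such a subset. \qed

\begin{theo}\label{exc}{\rm If $\g$ is simple of type $G_2$, $F_4$, $E_6$, $E_7$ or $E_8$, then $\U(\g)$ has no Gelfand--Tsetlin subalgebra.}\end{theo}

\pf Let $\Gamma$ be one. The modules $\Gamma a\Gamma$ are stable under commutators with $\Gamma$. So, for the Poincar\'e--Birkhoff--Witt filtration, $\gr\Gamma$ acts finitely on $\Sym(\g)$.

The dimension of the part of $\gr\Gamma$ of degree at most $m$ grows at least as $m^{b(\g)}$. On the other hand, a subalgebra of $\Sym(\g)$ of transcendence degree $b$ restricts injectively to a general affine subspace of dimension $b$, and so grows at most as $m^b$. Thus $\gr\Gamma$ has transcendence degree at least $b(\g)$.

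Next filter $\Sym(\g)$ by powers of the ideal generated by the basic invariants $c_1,\dots,c_r$. By Kostant's theorem the associated graded Poisson algebra is $\C[\N][c_1,\dots,c_r]$, with the $c_i$ central. The leading terms of $\gr\Gamma$ again act finitely. Their transcendence degree is unchanged, since a divisorial valuation restricts on a subfield to a divisorial or trivial one; this is a form of Ziglin's lemma \cite{Zi}.

Finally extend scalars from $\C[c_1,\dots,c_r]$ to the algebraic closure of its field of fractions, a field isomorphic to $\C$. Over this field we obtain an algebra of functions on the nilpotent cone which acts finitely and has transcendence degree at least $b(\g)-r=\frac12\dim\N$. This contradicts Proposition \ref{cone}. \qed

\section{Four restriction problems}\label{four}
We consider the following {\it basic pairs}:
\begin{itemize}
\item[(a)] $\mathfrak{sl}_3\oplus\mathfrak{sl}_3\supset\mathfrak{sl}_3$, embedded diagonally;
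\item[(b)] $\mathfrak{sl}_3\supset\mathfrak{so}_3$;
\item[(c)] $\mathfrak{sp}_6\supset\mathfrak{sp}_4\oplus\mathfrak{sp}_2$;
\item[(d)] $\mathfrak{gl}_4\oplus\mathfrak{sp}_4\supset\mathfrak{sp}_4$, embedded diagonally.
\end{itemize}
We take regular dominant weights $\lambda,\mu$, with one exception. In (d) the $\mathfrak{gl}_4$-component of $\lambda$ is $(a,0,0,0)$ with $a>0$, so that the first factor is a symmetric power of $\C^4$.

Let $\F=O_\lambda\times O_{-\mu}$ be the product of the compact coadjoint orbits of $G$ and $K$, and let $\Phi(\xi,\eta)=\xi|_\kk+\eta$ be the moment map of $K$. Call $(\lambda,\mu)$ {\it admissible} if $\Phi^{-1}(0)$ is nonempty and $K$ acts on it with finite stabilizers.

Admissible weights exist. In each case a general $\xi$ in a general $O_\lambda$ has finite stabilizer in $K$, so the projection of $O_\lambda$ to $\kk^*$ has interior points. Take for $\mu$ a rational regular weight among its regular values, and rescale. For admissible weights $\Sigma:=\Phi^{-1}(0)/K$ is a compact symplectic orbifold. Its dimension is $\dim O_\lambda-\dim K-\operatorname{rk}K$, which equals $2$ in all four cases.

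Let $\RR$ be the graded Poisson algebra of $K$-invariant polynomials on $\g^*$. In (d) we restrict them to the locus where the $\mathfrak{gl}_4$-component has rank at most one. The {\it Casimir functions} in $\RR$ are the images of homogeneous elements of positive degree of $\Sym(\g)^G$ and $\Sym(\kk)^K$. Let $\RR_0$ be the quotient of $\RR$ obtained by setting them to zero. Let $\C[S]$ be the quotient obtained by giving them their values at $(\lambda,\mu)$.

\begin{lemm}\label{surf}{\rm For admissible weights of a basic pair, $\gr\C[S]=\RR_0$. After doubling the degrees, $S$ is a Kleinian surface of type $E$, and $\Sigma$ is a real phase space in $S$.}\end{lemm}

\pf We first show that $\RR_0$ is generated by elements $X,Y,Z$ satisfying one of the relations
\begin{align}
Z^2&=\alpha Y^3+\beta X^4\ ,&\deg(X,Y,Z)&=(3,4,6)\ ,\label{e6}\\
Z^2&=\alpha Y^3+\beta X^3Y\ ,&\deg(X,Y,Z)&=(4,6,9)\ ,\label{e7}
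\end{align}
with $\alpha\beta\neq0$. These equations define the singularities $E_6$ and $E_7$.

(a) The invariants of two traceless $3\times3$ matrices $A,B$ are generated by the coefficients of $\tr(sA+tB)^2$ and $\tr(sA+tB)^3$, together with $Y=\tr[A,B]^2$ and $Z=\tr[A,B]^3$. Moreover $Z^2$ is a polynomial in the other generators \cite{ADS}. In $\RR_0$ the quadratic form vanishes and the cubic form is $Xst(s-t)$. By degree we get (\ref{e6}) for some $\alpha,\beta$.

In both of the following examples $A$, $B$ and $A+B$ are nilpotent. For $A=E_{12}+E_{23}$, $B=E_{21}-E_{32}$ we have $X=0$ and $Z=-6$, so $\alpha\neq0$. For $A=E_{12}+E_{31}$, $B=E_{23}-E_{31}$ we have $Y=0$ and $Z=-3$, so $\beta\neq0$.

(b) The orthogonal invariants of a matrix $A$ are generated by traces of words in $A$ and $B:=-A^t$ \cite{Pr}. The Casimir functions of (a) become Casimir functions of (b). So $\RR_0$ is a quotient of the ring found in (a).

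(c) Write an element of $\mathfrak{sp}_6$ in blocks as $\left(\begin{smallmatrix}y&w\\ w'&z\end{smallmatrix}\right)$, where $y\in\mathfrak{sp}_4$, $z\in\mathfrak{sl}_2$, and $-w'$ is the symplectic adjoint of $w\colon\C^2\to\C^4$. The $2\times2$ matrices $m_j:=w'y^jw$ are scalar for even $j$ and traceless for odd $j$. By the first fundamental theorem, the $\mathrm{Sp}_4$-invariants of $(y,w)$ are generated by the invariants of $y$ and the entries of $m_0,\dots,m_3$.

Let $\langle\cdot,\cdot\rangle$ be the symmetric bilinear form on $\mathfrak{sl}_2$ with $\langle z,z\rangle=\det z$. The $\mathrm{SL}_2$-invariants of the vectors $z,m_1,m_3$ are generated by their scalar products and their triple product $Z$. The element $Z^2$ is a nonzero multiple of their Gram determinant.

Modulo the Casimir functions, $m_j=0$ for $j\geq4$. The Schur complement formula for the characteristic polynomial then gives
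$$\Bigl(u-\frac{m_0}{u}-\frac{m_2}{u^3}\Bigr)^2+\det\Bigl(z+\frac{m_1}{u^2}+\frac{m_3}{u^4}\Bigr)=u^2\ ,\qquad\det z=0\ .$$
Put $X=m_2$ and $Y=\det m_1$. Comparing coefficients we get $m_0=0$, and the Gram determinant is
$$\begin{vmatrix}0&X&-Y/2\\X&Y&-X^2/2\\-Y/2&-X^2/2&0\end{vmatrix}=\frac{2X^3Y-Y^3}{4}\ .$$
This is (\ref{e7}).

(d) Functions on $4\times4$ matrices of rank at most one are the functions of $w\colon\C^2\to\C^4$ invariant under the diagonal torus of $\mathrm{SL}_2$. The trace of the matrix is proportional to $m_0$. Its projection to $\mathfrak{sp}_4$ is $-wz^{-1}w'$, where $z$ is now a fixed traceless diagonal matrix with $\gamma:=\det z\neq0$. Let $y$ be the second component.

The torus invariants of $m_1,m_3$ are again generated by the scalar products of $z,m_1,m_3$ and their triple product $Z$. Modulo the Casimir functions, the characteristic polynomial of $y-wz^{-1}w'$ gives
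$$\frac{m_2^2}{u^6}+\det\Bigl(z+\frac{m_1}{u^2}+\frac{m_3}{u^4}\Bigr)=\gamma\ .$$
With $X=m_2$ and $Y=\det m_1$, the Gram determinant is
$$\begin{vmatrix}\gamma&0&-Y/2\\0&Y&-X^2/2\\-Y/2&-X^2/2&0\end{vmatrix}=-\frac{\gamma X^4+Y^3}{4}\ .$$
Here $m_j$ has degree $j+1$, so this is (\ref{e6}).

In each case $\gr\C[S]$ is a quotient of $\RR_0$, and hence of the two-dimensional domain defined by (\ref{e6}) or (\ref{e7}). The algebra $\RR$ is generated by invariants which are real on the compact orbits, and they separate $K$-orbits. They embed $\Sigma$ in the real points of $S$. So every nonempty open subset of $\Sigma$ has Zariski closure of dimension two, and both quotient maps are isomorphisms.

The bracket of $\C[S]$ restricts to that of $\Sigma$, so it is nonzero. It lowers the doubled degree by at least $2$. Its leading part lifts to a nonzero homogeneous bivector on $\C^2\setminus0$, hence on $\C^2$, of degree at most $-2$. Such a bivector is constant. \qed

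\section{Eigenvalues and actions}\label{eig}
Fix a basic pair and admissible weights. For a positive integer $k$ put
$$\hbar:=1/k\ ,\qquad M_k:=(V_{k\lambda}\otimes W_{k\mu}^*)^K\ .$$
We allow our operators to depend polynomially on $k$, which is regarded as real.

\begin{lemm}\label{normal}{\rm Let $x\in\U(\g)^K[k]$ be Hermitian. Either $x$ acts on every $M_k$ as a scalar, or it acts on every $M_k$ as $c(k)+x'$, with the following properties. The polynomial $c$ is real. The element $x'\in\U(\g)^K[k]$ is Hermitian, of some degree $d$ when $k$ is given degree one. Its symbol of degree $d$, taken at $k=1$, is a nonconstant function $h\in\C[S]$, real on $\Sigma$.}\end{lemm}

\pf Choose real homogeneous invariants $f_0=1,f_1,\dots$ whose classes form a basis of $\RR_0$. By Lemma \ref{surf} they also form a basis of $\C[S]$. Let $\hat f_j\in\U(\g)^K$ be their symmetrizations, which are Hermitian.

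The Casimir functions lift to operators acting on $M_k$ by polynomials in $k$. In (d), the $2\times2$ minors lift to operators which kill all symmetric powers. By induction on the degree, $x$ acts on all $M_k$ as a finite sum $\sum_j a_j(k)\hat f_j$ with polynomial coefficients. Averaging with the adjoint, we may take the $a_j$ real. Put $c=a_0$ and $x'=\sum_{j>0}a_j\hat f_j$. If $x'\neq0$, its symbol is a nontrivial real combination of the $f_j$ with $j>0$. \qed

Suppose that the second alternative holds, and put $H:=\hbar^dx'$. We use the Berezin--Toeplitz quantization of $\F$, whose Hilbert spaces are $V_{k\lambda}\otimes W_{k\mu}^*$. It assigns equivariantly to $f\in C^\infty(\F)$ operators $T_f$ of norm at most $\sup|f|$. We need the following facts \cite{BMS,Ch1,Tu}.
\begin{itemize}
\item To every order in $\hbar$ we have $T_fT_g=T_{f*g}$, uniformly for $f,g$ in bounded subsets of $C^\infty(\F)$. Here $f*g=fg+O(\hbar)$ is an invariant product given by bidifferential operators, and $f*g-g*f=-i\hbar\{f,g\}+O(\hbar^2)$.
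\item For $a\in\g$ or $a\in\kk$, the operator $\hbar a$ equals $T_{a_0+\hbar a_1}$, where $a_0$ is the corresponding component of the moment map.
\item If $f$ vanishes near $m\in\F$, then $T_f$ sends the unit coherent state at $m$ to a vector of norm $O(\hbar^\infty)$.
\end{itemize}
In particular $H$ has an invariant formal symbol $\mathbf h=h+O(\hbar)$.

The next lemma is a weak form of the Bohr--Sommerfeld rule, compare \cite{Ch2}. We give a proof adapted to multiplicity spaces. Fix a family of ovals in $\Sigma$ over a compact interval $J$ of regular values of $h$, with period $P(E)$.

\begin{lemm}\label{ladder}{\rm For each $N\geq1$ there is a smooth function $\Omega(E,\hbar)$, with $\Omega(E,0)=2\pi/P(E)$, which has the following property. Put $\Psi(E):=E+\hbar\,\Omega(E,\hbar)$, and let $J'$ be a closed interval of positive length in the interior of $J$. For infinitely many $k$ there is an eigenvalue $E_k\in J'$ of $H$ on $M_k$ such that, for each fixed $n\geq0$, the number $\Psi^n(E_k)$ is within $O(\hbar^N)$ of an eigenvalue of $H$ on $M_k$.}\end{lemm}

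\pf Let $\Lambda_E:=\{\Phi=0,\ h=E\}\subset\F$. For $E\in J$ the map $(\Phi,h)$ is a submersion along $\Lambda_E$. Below, all functions may depend smoothly on $E$.

An invariant function $f$ vanishing on $\Lambda_E$ can be written as $g(h-E)+\sum_ig_i\Phi_i$. By averaging we make $g$ invariant and $(g_i)$ equivariant, with supports as close as we like to that of $f$. The operators of $\kk$ kill $M_k$. So, to every order in $\hbar$,
\begin{equation}\label{div}
T_fw=T_g(H-E)w+\hbar\,T_{f'}w\qquad\text{for }w\in M_k\ ,
\end{equation}
with an invariant formal symbol $f'$. If $f$ vanishes near $\Lambda_E$, we can repeat this step indefinitely. In that case $T_fw=O(\hbar^\infty)$ for unit eigenvectors $w\in M_k$ with eigenvalue $E$.

Choose an invariant open set $\mathcal U\subset\F$ which meets each $\Lambda_E$, $E\in J$, exactly in the preimage of our oval. Let $\chi$ be an invariant function, compactly supported in $\mathcal U$, which equals $1$ near all these preimages. A {\it quasimode} at $E=E_k\in J$ is a sequence of unit vectors $w\in M_k$ such that
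$$(H-E)w=O(\hbar^N)\ ,\qquad T_\chi w=w+O(\hbar)\ .$$
Since $H$ is Hermitian, $E$ is then within $O(\hbar^N)$ of its spectrum. It suffices to pass from a quasimode at $E$ to one at $\Psi(E)$, and to find a first quasimode.

\vskip .2cm
{\it The step.} We construct an invariant symbol $u=\sum_j\hbar^ju_j$, compactly supported in $\mathcal U$, and a series $\Omega=\sum_j\hbar^j\Omega_j(E)$, so that
$$\hbar^{-1}(\mathbf h*u-u*\mathbf h)-\Omega u$$
is reduced to zero, order by order, by the division (\ref{div}). Let $t$ be the time along the oval. At order zero we need $-i\partial_tu_0=\Omega_0u_0$ on the oval. We take $\Omega_0=2\pi/P(E)$ and $u_0=e^{i\Omega_0t}$ there. At order $j$ the equation on the oval is
$$(-i\partial_t-\Omega_0)u_j=\Omega_ju_0+r_j\ ,$$
where $r_j$ is already known. Choose $\Omega_j$ to cancel the Fourier coefficient of $r_j$ at $u_0$, solve for $u_j$, and extend $u_j$ to $\mathcal U$.

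Truncate both series at order $N$. If $w$ is a quasimode at $E$, then $w':=T_uw$ satisfies $(H-\Psi(E))w'=O(\hbar^N)$. The functions $\bar u_0u_0-\chi$ and $(\chi-1)u_0$ vanish on $\Lambda_E$. So (\ref{div}) gives
$$T_{\bar u_0}w'=w+O(\hbar)\ ,\qquad T_\chi w'=w'+O(\hbar)\ .$$
Thus $\|w'\|$ is bounded below. Since $H$ is Hermitian, $\operatorname{Im}\Psi(E)=O(\hbar^N)$, and we may replace $\Omega$ by its real part. Then $w'/\|w'\|$ is a quasimode at $\Psi(E)$.

\vskip .2cm
{\it The start.} Let $E_*$ be the midpoint of $J'$ and let $m\in\Lambda_{E_*}\cap\mathcal U$. Let $e$ be the unit coherent state at $m$ for $k=1$, and let $v_k$ be the projection of $e^{\otimes k}$ to $M_k$. Then
$$\|v_k\|^2=\int_K\langle ge,e\rangle^k\,dg\ .$$
We have $|\langle ge,e\rangle|<1$ outside the finite stabilizer $K_m$. Since $\Phi(m)=0$, near the identity $\langle\exp(a)e,e\rangle=1-\frac12\|ae\|^2+O(|a|^3)$, and the quadratic term is nondegenerate. Laplace's method gives $\|v_k\|^2\geq c\,k^{-\dim K/2}$, with $c>0$, for large multiples $k$ of $|K_m|$.

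Let $\varphi$ be an invariant function equal to $1$ near $m$. Take its support so small that $\chi=1$ near it and that $h$ maps it into the interior of $J'$. By equivariance $T_\varphi v_k=v_k+O(\hbar^\infty)$, so the norm of $T_\varphi$ on $M_k$ is at least $1/2$ for large $k$ as above. The dimension of $M_k$ is polynomially bounded. Hence some unit eigenvector $w\in M_k$ of $H$ satisfies $\|T_\varphi w\|\geq\hbar^A$, with $A$ fixed.

Its eigenvalue $E_k$ lies in $J'$ for large $k$. Otherwise repeated division of $\varphi$ by $h-E_k$ would give $T_\varphi w=O(\hbar^\infty)$. Since $T_\varphi T_\chi=T_\varphi+O(\hbar^\infty)$, the norm of $T_\chi w$ is also bounded below by a power of $\hbar$. The symbols $\mathbf h*\chi-\chi*\mathbf h$ and $\chi*\chi-\chi$ vanish near $\Lambda_{E_k}$, so their operators send $w$ to $O(\hbar^\infty)$. Therefore $T_\chi w/\|T_\chi w\|$ is a quasimode at $E_k$. \qed

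The vectors $v_k$ can be formed at any point of $\Phi^{-1}(0)$. Those attached to distinct $K$-orbits have exponentially small scalar products. In particular the dimensions of the $M_k$ are unbounded.

We now apply the auxiliary polynomial method for counting points on a curve, in the manner of Bombieri and Pila \cite{BP}.

\begin{prop}\label{scalar}{\rm Let $x\in\U(\g)^K[k]$ be Hermitian. Suppose that its eigenvalues on all $M_k$ are algebraic numbers of degree at most $D$. Then $x$ acts on every $M_k$ as a scalar.}\end{prop}

\pf Suppose not, and take $d$, $h$ and $H$ as above. We show that the action of every family of ovals is algebraic. This contradicts Lemmas \ref{action} and \ref{surf}.

We first bound the eigenvalues arithmetically. Expand $x$ in monomials in $k$ and a Chevalley basis. That a given algebraic number is an eigenvalue on $V_{k\lambda}$ is a polynomial condition over $\bar\Q$ on the coefficients of $x$. So we can specialize these coefficients to algebraic numbers, keeping all algebraic eigenvalues for all $k$. The Chevalley basis preserves a lattice in $V_{k\lambda}$ and acts by operators of norm $O(k)$. Hence there are positive integers $N_0,d_0$ such that, for each eigenvalue $e$ on $M_k$, the number $N_0e$ is an algebraic integer with all conjugates $O(k^{d_0})$.

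Let $L$ be a large integer, to be fixed below. Put $r=L^2$ and apply Lemma \ref{ladder} with $N=r$. We obtain eigenvalues $e_0,\dots,e_{r-1}$ of $x$ on $M_k$ such that
$$y_n:=\hbar^d(e_n-e_0)=\Psi^n(E_k)-E_k+O(\hbar^r)\ .$$
For $0\leq a,b<L$ put $F_{ab}(n):=(n\hbar)^ay_n^b$. Let $\Delta$ be the forward difference in $n$, and let $y(t)$ solve $y'=2\pi/P(y)$ with $y(0)=E_k$. The operator
$$F(t,E,\hbar)\mapsto\hbar^{-1}\bigl(F(t+\hbar,\Psi(E),\hbar)-F(t,E,\hbar)\bigr)$$
preserves smooth functions, and at $\hbar=0$ it equals $\partial_t+\Omega(E,0)\partial_E$. Therefore
\begin{equation}\label{diff}
\hbar^{-j}\Delta^jF_{ab}(0)=\frac{d^j}{dt^j}\Big|_{t=0}t^a\bigl(y(t)-y(0)\bigr)^b+O(\hbar)\ ,\qquad0\leq j<r\ .
\end{equation}

Consider sums $F=\sum c_{ab}F_{ab}$ with integer coefficients $|c_{ab}|\leq k^L$. The number $(N_0k^{d+1})^LF(n)$ is an algebraic integer of degree at most $D^2$, with conjugates $O(k^{(d+d_0+2)L})$. Taking its norm, we see that for large $k$
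\begin{equation}\label{liou}
F(n)=0\qquad\text{or}\qquad|F(n)|\geq k^{-\kappa L}\ ,
\end{equation}
where the positive integer $\kappa$ depends only on $d$, $d_0$ and $D$.

Fix $L>(\kappa+2)^2$ and put $s=(\kappa+2)L$, so that $s<r$ and $s^2<L^3$. There are at least $k^{L^3}$ choices of coefficients with $0\leq c_{ab}\leq k^L$. The vectors $(\Delta^jF(0))_{j<s}$ are $O(k^L)$, so they lie in $O(k^{s^2})$ cubes of side $k^{L-s}$. Subtracting two choices in one cube, we get coefficients, not all zero, for which $\Delta^jF(0)=O(k^{L-s})$ for $j<s$.

By (\ref{diff}) the same bound holds for $s\leq j<r$. Newton's formula gives $F(n)=O(k^{-(\kappa+1)L})$ for $0\leq n<r$. By (\ref{liou}) all these numbers vanish when $k$ is large.

Thus the $r\times r$ matrix on the left of (\ref{diff}) is singular. Pass to a subsequence along which $E_k$ converges to a point of $J'$. The functions $t^a(y-y(0))^b$ have the same span as the functions $t^ay^b$, and this span is unaffected by a change of the origin of time. So, for a fixed solution $y$, the Wronskian of the functions $t^ay(t)^b$ vanishes at some time when $y(t)\in J'$.

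The interval $J'$ is arbitrary and $L$ does not depend on it. Hence the Wronskian vanishes identically. The functions are analytic, so they are linearly dependent. Thus $y(t)$ is algebraic, and so is its inverse function, which is the action. \qed

\section{Missing labels}\label{seclab}
Call $x\in\U(\g)$ {\it tame} if its eigenvalues on the irreducible representations of $G$ are algebraic numbers, of degree bounded independently of the representation. The classical Gelfand--Tsetlin operators are tame.

\begin{theo}\label{labels}{\rm Let $\g\supset\kk$ be one of the following pairs:
\begin{itemize}
\item[(i)] $\g_0\oplus\g_0\supset\g_0$, where $\g_0$ is simple, of rank at least two and not of type $G_2$;
\item[(ii)] $\mathfrak{sl}_n\supset\mathfrak{so}_n$, where $n=3$ or $n\geq5$;
\item[(iii)] $\mathfrak{sl}_{2n}\supset\mathfrak{sp}_{2n}$, where $n\geq3$;
\item[(iv)] $\mathfrak{sp}_{2n}\supset\mathfrak{sp}_{2n-2m}\oplus\mathfrak{sp}_{2m}$, where $n\geq3$ and $0<m<n$.
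\end{itemize}
There is a sequence of multiplicity spaces, of unbounded dimension, on each of which every tame Hermitian element of $\U(\g)^K$ acts as a scalar. In particular, no family of tame Hermitian invariants has simple joint spectrum on all multiplicity spaces.}\end{theo}

\pf Symmetric powers of $\C^4$ are irreducible for $\mathfrak{sp}_4$. So case (i) with $\g_0=\mathfrak{sp}_4$ follows from Proposition \ref{scalar} for the pair (d), using the inclusion $\U(\mathfrak{sp}_4)\subset\U(\mathfrak{gl}_4)$.

In the other cases there is a rational element $\zeta$ of a Cartan subalgebra of $\kk$ with the following properties. Its centralizers $\mathfrak l\subset\g$ and $\mathfrak l_\kk\subset\kk$ have derived algebras which form a basic pair, and the center of $\mathfrak l_\kk$ is central in $\mathfrak l$. We choose it as follows.
\begin{itemize}
\item In (i) we use a subdiagram of type $A_2$, and get the pair (a).
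\item In (ii) with $n$ odd, we give $\zeta$ a kernel of dimension three and simple nonzero eigenvalues, and get (b).
\item In (ii) with $n$ even, and in (iii), we give $\zeta$ the eigenvalues $\pm1$ with multiplicity three, the others being simple and nonzero. We get (a), up to an automorphism of one summand.
\item In (iv) we give $\zeta$ simple nonzero eigenvalues, and a kernel which meets the two symplectic subspaces in dimensions four and two. We get (c).
\end{itemize}

Choose positive roots of $\g$ and $\kk$ for which $\zeta$ is dominant. Let $(\lambda',\mu')$ be admissible weights of the basic pair. After rescaling, $\lambda'$ extends to a dominant weight $\lambda$ of $G$. The top eigenspace of $\zeta$ in $V_{k\lambda}$ is the irreducible $\mathfrak l$-module of highest weight $k\lambda$. It is killed by all root vectors of $\g$ and $\kk$ whose roots are positive on $\zeta$.

Hence its $\mathfrak l_\kk$-highest vectors of weight $k\mu'$ are $\kk$-highest vectors, of a single weight $k\mu$. Conversely, every vector of weight $k\mu$ lies in the top eigenspace. So the space $M_k$ of the basic pair is a multiplicity space of $\g\supset\kk$.

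An element $x\in\U(\g)^K$ commutes with $\zeta$, and acts on the top eigenspace through its Harish-Chandra projection to $\U(\mathfrak l)$. This projection is $\mathfrak l_\kk$-invariant, and it is Hermitian if $x$ is. The center of $\mathfrak l$ acts by a character proportional to $k$. Substituting this character, we obtain a Hermitian invariant of the basic pair which depends polynomially on $k$. If $x$ is tame, Proposition \ref{scalar} shows that it acts on each $M_k$ as a scalar. The dimensions of the $M_k$ are unbounded, as noted after Lemma \ref{ladder}. \qed

\section{Comments}\label{com}
\paragraph{1.} For the pairs (a), (b) and (c), every tame Hermitian element $x$ of $\U(\g)^K$ is central in that algebra. Indeed, for $x_1\in\U(\g)^K$ the commutator $[x,x_1]$ vanishes on all $M_k$, for all admissible weights. If its principal symbol were nonzero at $m\in\Phi^{-1}(0)$, division by this symbol near the orbit of $m$ would give $v_k=O(\hbar^\infty)$. This contradicts the lower bound in the proof of Lemma \ref{ladder}. As the admissible weights vary, the first components of such points $m$ are Zariski dense in $\g^*$. So $[x,x_1]=0$.

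\paragraph{2.} The nilpotent cone of an exceptional Lie algebra is not isomorphic, as a Poisson variety, to a Coulomb branch in the sense of Braverman, Finkelberg and Nakajima \cite{BFN}. The coordinate ring of such a branch embeds in $\C(\mathfrak t)\otimes\C[T^\vee]$, with the bracket of the cotangent bundle of the dual torus, and contains $\C[\mathfrak t]^W$. Each element involves finitely many characters of $T^\vee$. So $\C[\mathfrak t]^W$ acts finitely, and Proposition \ref{cone} applies.

\paragraph{3.} Theorem \ref{labels} leaves open tensor products for $G_2$, the pair $\mathfrak{sl}_4\supset\mathfrak{so}_4$, and labels which are not Hermitian. The proof of Theorem \ref{exc} does not apply to $\mathfrak{sp}_{2n}$, whose subregular singularity has an unstable form preserved by monodromy. Both theorems concern labels in the enveloping algebra. They do not conflict with Molev's bases for $\mathfrak{sp}_{2n}$ \cite{Mo}, which are not defined as eigenbases of Hermitian elements of $\U(\mathfrak{sp}_{2n})$.

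\end{document}
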